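\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\ol}{\overline}

\begin{document}

\title{\bf Groups Acting on $CAT(0)$ Spaces without 3-Flats}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\small {\bf Abstract.}
Suppose that a group $G$ acts properly and cocompactly on a $CAT(0)$ space containing no
$3$-flat. We prove that every subgroup of $G$ is virtually abelian or contains a nonabelian
free group. The space need not have a cell structure or be geodesically complete, and its
dimension is arbitrary. The same conclusion holds for spaces of any rank in which antipodal
points of the ideal boundary are always joined by a geodesic, and for products of spaces of
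these two kinds.}

\section{Introduction}

The subject of this paper is the subgroup structure of groups acting on $CAT(0)$ spaces.
Throughout, $CAT(0)$ spaces are proper and actions are by isometries. A \emph{$k$-flat}
($k\ge 0$) is a convex subset isometric to $\R^k$. We say that a group satisfies the
\emph{Tits alternative} if each of its subgroups is virtually $\Z^k$ for some $k\ge 0$ or
contains $F_2$, the free group of rank two.

Let $G$ act properly and cocompactly on a $CAT(0)$ space $X$. Whether $G$ must satisfy the
Tits alternative is a long-standing question. X.~Xie (\cite{X}) gave a positive answer for
square complexes containing no fake plane, that is, no plane made of five quarter planes
around a vertex. M.~Sageev and D.~Wise (\cite{SW}, see also \cite{CS}) removed this
hypothesis and treated cube complexes of all finite dimensions. D.~Osajda and P.~Przytycki
(\cite{OP}) settled the case of $2$-dimensional complexes with piecewise smooth metrics, and
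R.~Ji and Y.~Wu (\cite{JW}) studied visibility spaces.

Less is known about spaces that contain flats and have no cell structure. Using work of
R.~Ricks (\cite{R}), S.~Stadler (\cite{S1}) proved rank rigidity for geodesically complete
spaces without $3$-flats. He deduced that in this case $G$ itself is a Bieberbach group or
contains $F_2$; his result does not concern the subgroups of $G$. For arbitrary $X$,
J.~Hou, H.~Izeki, R.~Ji, A.~Karlsson and Y.~Wu (\cite{HIJKW}) recently showed that the
torsion subgroups of $G$ are finite.

Our main result is the following.

\begin{Th}\label{main}
Suppose that a group $G$ acts properly and cocompactly on a $CAT(0)$ space $X$ which
contains no $3$-flat. Then $G$ satisfies the Tits alternative.
\end{Th}

The hypothesis holds if $X$ has dimension two. It can also be checked on the group alone: a
$3$-flat gives a quasi-isometric embedding of $\Z^3$ in $G$, and then the rational
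cohomological dimension of $G$ is at least three (\cite{Sa}).

\begin{Cor}\label{dimtwo}
Suppose that $G$ acts properly and cocompactly on a $CAT(0)$ space $X$. If $X$ has
topological dimension at most two, or if $G$ has rational cohomological dimension at most
two, then $G$ satisfies the Tits alternative.
\end{Cor}

There are $CAT(0)$ groups of cohomological dimension two that do not act properly and
cocompactly on any $CAT(0)$ $2$-complex (\cite{Br}, \cite{BC}), so the second case cannot be
reduced to the theorems on $2$-complexes.

Part of the proof works in every rank. Two points of the ideal boundary $\p X$ are
\emph{antipodal} if their Tits distance is at least $\pi$. Following the terminology of
\cite{X}, we call $X$ \emph{$\pi$-visible} if any two antipodal points are the endpoints of
a geodesic line. Visibility spaces, nonpositively curved symmetric spaces and Euclidean
buildings are $\pi$-visible. Theorem \ref{main} is contained in the case $n=1$ of the next
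theorem.

\begin{Th}\label{product}
Let $X=X_1\times\cdots\times X_n$, where each $X_i$ is a $CAT(0)$ space that is
$\pi$-visible or contains no $3$-flat. If $G$ acts properly and cocompactly on $X$ by
isometries of the form $(g_1,\dots,g_n)$, then $G$ satisfies the Tits alternative.
\end{Th}

Theorem \ref{product} is deduced from two results in which the action need not be proper. An
action of a finitely generated group $H$ is \emph{nonelementary} if $H$ fixes no point of
$\p X$ and leaves no flat invariant; points and lines count as flats. A random walk on such
a group determines a closed invariant set $A\subset\p X$. The difficulty in playing
ping-pong on $A$ is that antipodality is not an open condition. We show (Theorem
\ref{criterion}) that a gap in a closed invariant set, along the Tits geodesics between two
points of $A$, is an adequate substitute. Together with Baire's theorem this gives:

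\vspace{3mm}
\noindent
{\bf Theorem \ref{pivisi}.}
\emph{A finitely generated group with a nonelementary action on a $\pi$-visible $CAT(0)$
space contains $F_2$.}

\vspace{3mm}

When $X$ has no $3$-flat and $H$ does not contain $F_2$, the same criterion forces $A$ to be
a convex subset of the Tits boundary, of diameter $\pi$, which branches everywhere. We show
(Theorem \ref{branching}) that this cannot happen near the endpoints of an axis, and obtain:

\vspace{3mm}
\noindent
{\bf Theorem \ref{ranktwo}.}
\emph{Let $X$ be a $CAT(0)$ space with cocompact isometry group and no $3$-flat. If a
finitely generated group $H$ has a nonelementary action on $X$ in which some element is
hyperbolic, then $H$ contains $F_2$.}

\vspace{3mm}

Several ideas come from earlier work. The ping-pong argument rests on the $\pi$-convergence
of P.~Papasoglu and E.~Swenson (\cite{PS}). Closed invariant subsets of the boundary were
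used in a related way by W.~Ballmann and S.~Buyalo (\cite{BB}), and in \cite{X} and
\cite{R}. Random walks enter through the theorems of H.~Izeki and of A.~Karlsson and
G.~Margulis, as they do in \cite{HIJKW}. Taking limits of half-planes attached at smaller
and smaller angles, and minimizing Busemann functions on parallel sets, are ideas from
Stadler's papers \cite{S1}, \cite{S2}; see also \cite[Lemma 2.3.1]{HK}. The argument in
\cite{S1} uses geometric measure theory, while here a periodic line lets us use convexity
alone.

We do not prove the Tits alternative for all $CAT(0)$ groups. Sections \ref{free} and
\ref{visibility} apply to any counterexample, but Sections \ref{branch} and \ref{noflat} use
that the Tits boundary is one-dimensional. Nor do we recover the part of \cite{OP} that
deals with complexes admitting no cocompact action.

Section \ref{pre} collects the facts we need about ideal boundaries, parallel sets and
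random walks. The criterion for free subgroups is established in Section \ref{free} and
applied to $\pi$-visible spaces in Section \ref{visibility}. Section \ref{branch} studies
branching in the Tits boundary, and Section \ref{noflat} contains the proof of Theorem
\ref{ranktwo}. Theorems \ref{main} and \ref{product} are proved in Section \ref{subgroups}.

\section{Preliminaries}\label{pre}

Our general reference is \cite{BH}. We fix a $CAT(0)$ space $X$ and a base point $o\in X$.

\subsection{The Ideal Boundary}

The space $\ol X=X\cup\p X$ with the cone topology is compact and metrizable. Topological
terms refer to this topology unless the Tits metric is mentioned. We write $d_T$ for the
Tits metric, $\p_TX$ for $(\p X,d_T)$, and $\angle=\min\{d_T,\pi\}$ for the angular metric.
The Busemann function of $\xi\in\p X$ that vanishes at $o$ is denoted by $b_\xi$. The
following facts are standard (\cite[II.8, II.9]{BH}).

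\begin{Prop}\label{basic}
\emph{(i)} $\p_TX$ is $CAT(1)$, and two points at finite distance are joined by a minimal
geodesic.

\noindent\emph{(ii)} $\angle$ is lower semicontinuous on $\p X\times\p X$, and convergence
with respect to $\angle$ implies convergence in the cone topology.

\noindent\emph{(iii)} If $\rho,\rho'$ are rays from one point to $\xi,\xi'$, then
$d(\rho(t),\rho'(t))/t\to 2\sin(\angle(\xi,\xi')/2)$ as $t\to\infty$.

\noindent\emph{(iv)} $b_\xi$ is convex and $1$-Lipschitz, and depends continuously on $\xi$.
If $\rho$ is a ray to $\eta$, then $\big(b_\xi(\rho(t))-b_\xi(\rho(0))\big)/t$ is
nondecreasing in $t$ and tends to $-\cos\angle(\xi,\eta)$.
\end{Prop}

A Tits geodesic will always be a minimal one. A Tits geodesic of length $\pi$ is called a
\emph{meridian} between its endpoints.

The next lemma is the $\pi$-convergence of \cite{PS}. We include the proof, since we apply
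it to groups that need not be discrete.

\begin{Le}\label{piconv}
Let $h_n$ be isometries with $h_no\to p\in\p X$ and $h_n^{-1}o\to q\in\p X$. If
$\zeta_n\to\zeta$ and $h_n\zeta_n\to\zeta'$ in $\p X$, then
$\angle(\zeta,q)+\angle(\zeta',p)\le\pi$.
\end{Le}

\begin{proof}
Fix $t>0$. Let $x_n$ and $y_n$ be the points of the segment from $o$ to $h_n^{-1}o$ at
distance $t$ from $o$ and from $h_n^{-1}o$ respectively. By convexity,
$$b_{\zeta_n}(x_n)\le b_{\zeta_n}(h_n^{-1}o)-b_{\zeta_n}(y_n)=-b_{h_n\zeta_n}(h_ny_n).$$
If $\rho_p,\rho_q$ are the rays from $o$ to $p,q$, then $x_n\to\rho_q(t)$ and
$h_ny_n\to\rho_p(t)$. Hence $b_\zeta(\rho_q(t))\le-b_{\zeta'}(\rho_p(t))$. Dividing by $t$
and letting $t\to\infty$ gives $-\cos\angle(\zeta,q)\le\cos\angle(\zeta',p)$.
\end{proof}

\subsection{Parallel Sets}\label{parallel}

The union $P(E)$ of the flats parallel to a flat $E$ is closed and convex, and splits as
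$E\times Y$. If $E$ is a point, then $Y=X$. An isometry that fixes $\p E$ pointwise
preserves $P(E)$ and its splitting, and acts on the factor $E$ by a translation.

Let $a$ be a hyperbolic isometry, $L$ an axis, and $a^+,a^-$ the attracting and repelling
endpoints of $L$. We write $P(L)=\R\times Y$ and $L=\R\times\{y_0\}$. Then
$a(t,y)=(t+l,a_0y)$, where $l>0$ and $a_0$ is an isometry of $Y$ fixing $y_0$. The boundary
$\p P(L)$ consists of the points $\zeta$ with $\angle(\zeta,a^+)+\angle(\zeta,a^-)=\pi$.
Each $u\in\p Y$ determines a meridian from $a^+$ to $a^-$, and all meridians from $a^+$ to
$a^-$ arise in this way. We denote by $u(s)$, $0\le s\le\pi$, the point of this meridian at
distance $s$ from $a^+$.

We shall also use the following remark. If $C$ is closed and convex, and two points of
$\p C$ are joined by a line in $X$, then they are joined by a line in $C$. Indeed, the
distance to $C$ is convex and bounded along the line, hence constant, so the line projects
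to a parallel line in $C$. In particular, closed convex subsets of $\pi$-visible spaces are
$\pi$-visible.

\subsection{Spaces without 3-Flats}

\begin{Le}\label{tree}
Suppose that $X$ has cocompact isometry group and contains no $3$-flat.

\noindent\emph{(i)} Every simple closed curve in $\p_TX$ has length at least $2\pi$.

\noindent\emph{(ii)} The endpoints of an embedded arc of length $\lambda$ in $\p_TX$ are at
Tits distance at least $\min\{\lambda,2\pi-\lambda\}$. In particular, an embedded arc of
length at most $\pi$ is a geodesic.

\noindent\emph{(iii)} Two distinct meridians between $p$ and $q$ form an isometrically
embedded circle of length $2\pi$. If two such meridians exist, then $p$ and $q$ are joined
by a line.
\end{Le}

\begin{proof}
By B.~Kleiner's results \cite[Theorems A and C]{K}, compact subsets of $\p_TX$ have
topological dimension at most one. A closed curve of length less than $2\pi$ is contracted
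along the geodesics to one of its points, and the contraction has compact image. On the
other hand, a circle embedded in a compact metric space of dimension one is a retract of
that space (\cite[Chapter VI]{HW}). This proves (i).

If two distinct embedded arcs have the same endpoints, their union contains a simple closed
curve. Applying this to the given arc and a geodesic between its endpoints gives (ii).
Applied to two meridians, it shows that they meet only at $p$ and $q$, and by (ii) the
resulting circle is isometrically embedded. When the Tits boundary is one-dimensional, every
such circle is the boundary of a $2$-flat (B.~Leeb \cite[Proposition 2.1]{L}). This flat
contains a line from $p$ to $q$.
\end{proof}

\subsection{Random Walks}\label{walks}

Let $H$ be a finitely generated group acting on $X$, and let $\mu$ be the uniform measure on
a finite symmetric generating set. Let $(g_i)_{i\in\Z}$ be independent random elements with
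law $\mu$, and put $Z_n=g_1\cdots g_n$. By the subadditive ergodic theorem, $d(o,Z_no)/n$
converges almost surely to a constant $\kappa\ge 0$.

\begin{Th}\label{drift}
\emph{(i) (H.~Izeki \cite[Theorem A]{I})} If $\kappa=0$, then $H$ fixes a point of $\p X$ or
leaves a flat invariant.

\noindent\emph{(ii) (A.~Karlsson, G.~Margulis \cite{KM})} If $\kappa>0$, then almost surely
there is a ray $\rho$ from $o$ such that $d(Z_no,\rho(\kappa n))/n\to 0$.
\end{Th}

So if the action is nonelementary, $Z_no$ converges almost surely to a point
$\xi^+\in\p X$. We denote the law of $\xi^+$ by $\nu$, and the support of $\nu$ by $A$.
Since $\nu=\sum_g\mu(g)\,g\nu$, the closed set $A$ is $H$-invariant.

\section{Free Subgroups}\label{free}

In this section $X$ is an arbitrary $CAT(0)$ space and $H$ is a finitely generated group
with a nonelementary action on $X$. The aim is Theorem \ref{criterion}.

\subsection{The Hitting Measure}

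The use of the two-sided walk in the next lemma is standard; compare \cite{Ka}.

\begin{Le}\label{hitting}
\emph{(i)} $\nu\times\nu$-almost every pair of points is antipodal.

\noindent\emph{(ii)} Every $H$-invariant Borel subset of $A\times A$ has
$\nu\times\nu$-measure $0$ or $1$.

\noindent\emph{(iii)} For all $p,q\in A$ there are $h_n\in H$ with $h_no\to p$ and
$h_n^{-1}o\to q$.
\end{Le}

\begin{proof}
Put $Z_{-n}=g_0^{-1}g_{-1}^{-1}\cdots g_{1-n}^{-1}$. As $\mu$ is symmetric, $(Z_{-n})$ is an
independent copy of $(Z_n)$. Let $\xi^-=\lim Z_{-n}o$, so that $(\xi^-,\xi^+)$ has law
$\nu\times\nu$, and let $\rho^\pm$ be the rays from $o$ to $\xi^\pm$.

(i) The element $Z_{-n}^{-1}Z_n$ has the law of $Z_{2n}$. By Theorem \ref{drift}(ii) it
follows that $d(\rho^-(\kappa n),\rho^+(\kappa n))/(\kappa n)\to 2$ in probability. Now use
Proposition \ref{basic}(iii).

(ii) Shifting the sequence $(g_i)$ by one step replaces $(\xi^-,\xi^+)$ by
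$(g_1^{-1}\xi^-,g_1^{-1}\xi^+)$. The claim follows from the ergodicity of the shift.

(iii) Let $D$ be a metric inducing the topology of $\ol X$, and put
$W_n=g_{2n}^{-1}\cdots g_{n+1}^{-1}$. The pair $(W_n,Z_{2n}^{-1})$ has the same law as
$(Z_n,Z_{2n})$. Hence both $D(Z_no,Z_{2n}o)$ and $D(W_no,Z_{2n}^{-1}o)$ tend to $0$ in
probability. Since $Z_n$ and $W_n$ are independent, $(Z_{2n}o,Z_{2n}^{-1}o)$ converges in
law to $\nu\times\nu$. So every neighborhood of $(p,q)$ contains a pair $(ho,h^{-1}o)$.
\end{proof}

For $\zeta\in\p X$ put
$$\delta(\zeta)=\int\angle(\zeta,\xi)\,d\nu(\xi).$$
By Fatou's lemma, $\delta$ is lower semicontinuous. Let $\theta$ be its minimum, and let
$M\subset\p X$ be the nonempty closed set on which the minimum is attained.

\begin{Le}\label{minimum}
The set $M$ is $H$-invariant, and $\pi/2\le\theta\le\pi$. Moreover:

\noindent\emph{(i)} if $\zeta\in M$, then $\angle(\zeta,\xi)=\theta$ for $\nu$-almost every
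$\xi$, and $\angle(\zeta,\xi)\le\theta$ for every $\xi\in A$;

\noindent\emph{(ii)} for every $p\in A$ there is $\zeta\in M$ with
$\angle(p,\zeta)\le\pi-\theta$.
\end{Le}

\begin{proof}
The point $Z_n^{-1}\xi^+$ has law $\nu$ and is independent of $g_1,\dots,g_n$. So the
conditional expectation of $\angle(\zeta,\xi^+)$ given $g_1,\dots,g_n$ is
$\delta(Z_n^{-1}\zeta)$. For $n=1$ this gives
$\delta(\zeta)=\sum_g\mu(g)\delta(g^{-1}\zeta)$, and therefore $M$ is invariant. If
$\zeta\in M$, all these conditional expectations equal $\theta$. By the martingale
convergence theorem, $\angle(\zeta,\xi^+)=\theta$ almost surely. The set
$\{\xi:\angle(\zeta,\xi)>\theta\}$ is then open and null, so it misses $A$. This proves (i),
and Lemma \ref{hitting}(i) gives $2\theta\ge\pi$.

For (ii), choose $\zeta_0\in M$ and $q\in A$ with $\angle(\zeta_0,q)=\theta$, and take $h_n$
as in Lemma \ref{hitting}(iii). By Lemma \ref{piconv}, any accumulation point $\zeta$ of
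$h_n\zeta_0$ has the required property.
\end{proof}

\subsection{A Criterion for Free Subgroups}

\begin{Th}\label{criterion}
Let $B\subset\p X$ be closed and $H$-invariant, and let $0<r<\pi/2$. Suppose that every
point of $A$ is within angle $r$ of a point of $B$. If $H$ does not contain $F_2$, then for
all $p,q\in A$ there is $\zeta\in B$ with
$$\angle(p,\zeta)\le r\qquad\text{and}\qquad\angle(\zeta,q)\le\pi-r.$$
\end{Th}

\begin{proof}
Let $S$ be the set of pairs $(p,q)\in A\times A$ for which such a point $\zeta$ exists. It
is $H$-invariant, and it is closed because $B$ is compact and $\angle$ is lower
semicontinuous. Assume $S\ne A\times A$. The complement of $S$ is open, so it has positive
measure, and by Lemma \ref{hitting}(ii) it has full measure. We can therefore choose
$p_1,p_2,p_3,p_4\in A$ with $(p_i,p_j)\notin S$ whenever $i\ne j$. Put
$$K_i=\{\zeta\in B:\angle(\zeta,p_i)\le r\},\qquad
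O_i=\{\zeta\in B:\angle(\zeta,p_i)>\pi-r\}.$$
Each $K_i$ is compact and nonempty, each $O_i$ is open in $B$, and $K_i\subset O_j$ for
$i\ne j$. Since $r<\pi/2$, the sets $K_j$ and $O_j$ are disjoint, so the $K_i$ are pairwise
disjoint. Choose pairwise disjoint sets $U_i\supset K_i$, open in $B$, such that
$\ol{U_i}\subset O_j$ for $i\ne j$.

Take $h_n\in H$ with $h_no\to p_1$ and $h_n^{-1}o\to p_2$. We claim that
$h_n(U_i)\subset U_1$ for $i\ne 2$ and large $n$. Otherwise, after passing to a subsequence,
there are $\zeta_n\in U_i$ with $\zeta_n\to\zeta\in O_2$ and
$h_n\zeta_n\to\zeta'\in B- U_1$. But Lemma \ref{piconv} gives $\angle(\zeta',p_1)<r$, so
$\zeta'\in K_1\subset U_1$. This proves the claim. In the same way
$h_n^{-1}(U_i)\subset U_2$ for $i\ne 1$ and large $n$.

Repeating this for $p_3,p_4$, we obtain $k_1,k_2,k_3,k_4\in H$, with $k_2=k_1^{-1}$ and
$k_4=k_3^{-1}$, such that $k_j(U_i)\subset U_j$ unless $i=\bar\jmath$. Here
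$\bar 1=2$, $\bar 2=1$, $\bar 3=4$, $\bar 4=3$. Given a nonempty reduced word
$k_{j_1}\cdots k_{j_m}$, choose $i$ different from $j_1$ and $\bar\jmath_m$. The word maps
$U_i$ into $U_{j_1}$, so it is not the identity. Thus $k_1$ and $k_3$ generate $F_2$, a
contradiction.
\end{proof}

The hypothesis on $B$ holds for $B=A$ and every $r\in(0,\pi/2)$. By Lemma
\ref{minimum}(ii) it holds for $B=M$ when $\pi-\theta<r<\pi/2$. Note that if $p$ and $q$ are
antipodal, both inequalities in Theorem \ref{criterion} are equalities, and $\zeta$ lies on
a meridian between $p$ and $q$.

\section{$\pi$-Visibility}\label{visibility}

We keep the assumptions of Section \ref{free}.

\begin{Prop}\label{baire}
If $H$ does not contain $F_2$, then the antipodal pairs that are not joined by a line are
dense in $A\times A$.
\end{Prop}

\begin{proof}
For an integer $m\ge 1$, let $\Lambda_m\subset A\times A$ be the set of pairs joined by a
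line that passes within distance $m$ of $o$. It is closed, since $X$ is proper. Suppose that
it contains $U\times V$, where $U,V$ are nonempty and open in $A$, and pick $p\in U$,
$q\in V$. By Theorem \ref{criterion}, for each $r\in(0,\pi/2)$ there is $\zeta_r\in A$ with
$\angle(p,\zeta_r)\le r$ and $\angle(\zeta_r,q)\le\pi-r$. For small $r$ we have
$\zeta_r\in U$. Then $\zeta_r$ and $q$ are joined by a line without being antipodal, which
is absurd. So $\Lambda_m$ is nowhere dense.

The set of pairs with $\angle>\pi-1/m$ is open in $A\times A$, and it is dense by Lemma
\ref{hitting}(i). The proposition now follows from Baire's theorem.
\end{proof}

A $\pi$-visible space has no pair of the kind provided by Proposition \ref{baire}. This
proves:

\begin{Th}\label{pivisi}
A finitely generated group with a nonelementary action on a $\pi$-visible $CAT(0)$ space
contains $F_2$.
\end{Th}

\section{Branching near the Endpoints of an Axis}\label{branch}

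In this section $X$ has cocompact isometry group and contains no $3$-flat. No group is
involved apart from a single hyperbolic isometry. We prove the following.

\begin{Th}\label{branching}
Let $a$ be a hyperbolic isometry of $X$, and let $C\subset\p X$ be an $a$-invariant set
containing $a^+$ and $a^-$. Suppose that any two points of $C$ are joined in $C$ by a Tits
geodesic of length at most $\pi$. Then there is a set $\sigma\subset C$, the union of one or
two meridians from $a^+$ to $a^-$, such that no point of $C$ is antipodal to all points of
$\sigma$.
\end{Th}

The set $C$ contains at least one meridian from $a^+$ to $a^-$. We distinguish two cases,
according to whether it contains a second one. Both are reduced to the next lemma.

\subsection{Half-Planes Almost Parallel to an Axis}

We use the notation of Section \ref{parallel}. Informally, the lemma says that no half-plane
can branch off from $P(L)$ along a line that crosses the axis at a very small angle. The
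point $w$ stands for the direction in which such a half-plane leaves.

\begin{Le}\label{key}
Let $L$ be an axis of a hyperbolic isometry $a$, let $P(L)=\R\times Y$, and let $u,u'$ be
distinct points of $\p Y$. There is $s_0\in(0,1)$ such that for $0<s<s_0$ no point
$w\in\p X$ has both of the following properties:

\noindent\emph{(1)} $\angle(w,u(s))\le(\pi+s)/2$ and $\angle(w,u'(\pi-s))\le(\pi+s)/2$;

\noindent\emph{(2)} the restriction of $b_w$ to $L$ attains a minimum.
\end{Le}

\begin{proof}
Suppose that $w_n$ has both properties for $s=s_n$, where $1>s_n\to 0$. Let $(t_n,y_0)$ be a
minimum point of $b_{w_n}$ on $L$. After applying a power $a^{k_n}$ we may assume
$0\le t_n\le l$. This replaces $u$ and $u'$ by $u_n=a_0^{k_n}u$ and $u_n'=a_0^{k_n}u'$. Let
$\rho_n,\rho_n'$ be the rays in $Y$ from $y_0$ to $u_n,u_n'$. For $y\in Y$ define
$$\psi_n(y)=\inf_{t\in\R}b_{w_n}(t,y)-b_{w_n}(t_n,y_0).$$
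This function is finite, convex and $1$-Lipschitz, and $\psi_n(y_0)=0$.

The curve $r\mapsto(t_n+r\cot s_n,\rho_n(r))$ is a ray to $u_n(s_n)$, traversed with speed
$1/\sin s_n$. By (1) and Proposition \ref{basic}(iv),
$$\psi_n(\rho_n(r))\le\frac{\sin(s_n/2)}{\sin s_n}\,r\le\frac23\,r
\qquad\text{for all } r\ge 0.$$
The curve $r\mapsto(t_n-r\cot s_n,\rho'_n(r))$ gives the same bound for
$\psi_n(\rho_n'(r))$.

Pass to a subsequence such that $w_n\to w$, $t_n\to t_\infty$, $\rho_n\to\rho$,
$\rho_n'\to\rho'$, and $\psi_n\to\psi$ uniformly on compact sets. The distance
$d(\rho_n(r),\rho'_n(r))$ does not depend on $n$, so $\rho$ and $\rho'$ have distinct
endpoints in $\p Y$. Both $\psi(\rho(r))$ and $\psi(\rho'(r))$ are at most $2r/3$.

By (1), $\angle(w_n,a^\pm)\le\pi/2+3s_n/2$. Hence $\angle(w,a^\pm)\le\pi/2$, which means
that $w=v(\pi/2)$ for some $v\in\p Y$. Let $\tau$ be the ray in $Y$ from $y_0$ to $v$. Then
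$r\mapsto(t_\infty,\tau(r))$ is a ray to $w$, and therefore
$$\psi(\tau(r))\le b_w(t_\infty,\tau(r))-b_w(t_\infty,y_0)=-r.$$

One of the rays $\rho,\rho'$, say $\rho$, does not end at $v$. Distinct points of $\p Y$ are
antipodal by Lemma \ref{tree}(iii), so $d(\rho(r),\tau(r))/r\to 2$. By the $CAT(0)$
inequality, the midpoint $m_r$ of $\rho(r)$ and $\tau(r)$ satisfies $d(y_0,m_r)/r\to 0$. But
$\psi$ is $1$-Lipschitz and convex, so
$$-d(y_0,m_r)\le\psi(m_r)\le\frac12\Big(\frac23\,r-r\Big)=-\frac r6.$$
This is a contradiction for large $r$.
\end{proof}

\subsection{When There Are Two Meridians}

\begin{Prop}\label{two}
Theorem \ref{branching} holds if $C$ contains at least two meridians from $a^+$ to $a^-$.
\end{Prop}

\begin{proof}
Fix an axis $L$. Let $u,u'\in\p Y$ correspond to two meridians in $C$, and let $\sigma$ be
the circle they form. Suppose that $\eta\in C$ is antipodal to all points of $\sigma$. Take
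$s_0$ from Lemma \ref{key}, fix $0<s<s_0$, and put $\epsilon=s/2$. The points $\zeta=u(s)$
and $\hat\zeta=u'(\pi-s)$ are opposite on $\sigma$.

Let $c\subset C$ be a meridian from $\zeta$ to $\eta$. It meets $\sigma$ only at $\zeta$,
since its other points are at distance less than $\pi$ from $\eta$. Let $c'$ be a Tits
geodesic of length at most $\pi$ from $c(\epsilon)$ to $\hat\zeta$. It avoids $\zeta$,
because a path through $\zeta$ would have length at least $\pi+\epsilon$. Follow $c$ from
$\zeta$ until it first meets $c'$, and then follow $c'$ to $\hat\zeta$. This gives an
embedded arc of length at most $\pi+\epsilon$ which leaves $\sigma$ at once. Let $\zeta'$ be
the point where it first returns to $\sigma$, and let $\gamma$ be the subarc from $\zeta$ to
$\zeta'$.

Write $\lambda$ for the length of $\gamma$, and $d=d_T(\zeta,\zeta')\le\pi$. Lemma
\ref{tree}(i) gives $\lambda+d\ge 2\pi$. The rest of the arc has length at least
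$d_T(\zeta',\hat\zeta)=\pi-d$, so $\lambda\le d+\epsilon$. It follows that
$$\pi\le\lambda\le\pi+\epsilon\qquad\text{and}\qquad
d_T(\zeta',\hat\zeta)\le\epsilon/2.$$
The midpoint $w$ of $\gamma$ is therefore within $\pi/2+\epsilon=(\pi+s)/2$ of both $\zeta$
and $\hat\zeta$. This is property (1) of Lemma \ref{key}.

Go from $w$ along $\gamma$ to $\zeta$, and then along $\sigma$ to $a^+$. This is an embedded
arc of length $\lambda/2+s$. Go from $w$ along $\gamma$ to $\zeta'$, and then along $\sigma$
to $a^-$. This is an embedded arc whose length differs from $\lambda/2+s$ by at most $s/4$.
Both lengths lie in $(\pi/2,\pi]$, so $\angle(w,a^\pm)>\pi/2$ by Lemma \ref{tree}(ii). Thus
$b_w$ tends to $+\infty$ at both ends of $L$, and $w$ has property (2) as well. This
contradicts Lemma \ref{key}.
\end{proof}

\subsection{When There Is One Meridian}

\begin{Prop}\label{one}
Theorem \ref{branching} holds if $C$ contains exactly one meridian from $a^+$ to $a^-$.
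\end{Prop}

\begin{proof}
Let $\sigma$ be this meridian, let $u\in\p Y$ correspond to it, and suppose that $\eta\in C$
is antipodal to all points of $\sigma$. Since $\sigma$ is $a$-invariant, $a_0$ fixes the ray
from $y_0$ to $u$ pointwise. The product of $\R$ with this ray is a flat half-plane $\Pi$.
We give it coordinates $(t,y)$, $y\ge 0$, so that $a(t,y)=(t+l,y)$ and $u(s)$ is the
direction of the vector $e_s=(\cos s,\sin s)$.

We first pass to a limit far inside $\Pi$. Choose isometries $f_k$ of $X$ that carry the
points $(0,k)$ into a fixed compact set. After passing to a subsequence, the maps
$(t,y)\mapsto f_k(t,k+y)$ converge to an isometric embedding $\phi:\R^2\to X$, and the
isometries $f_kaf_k^{-1}$ converge to an isometry $a'$ with $a'\phi(t,y)=\phi(t+l,y)$. So
$a'$ is hyperbolic, $L'=\phi(\R\times\{0\})$ is an axis, and the boundary of $\phi(\R^2)$
consists of two meridians between the endpoints of $L'$. Let $s_0$ be the number given by
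Lemma \ref{key} for $a'$, $L'$ and these two meridians, and fix $0<s<s_0$. We shall find a
point $w'$ that contradicts the lemma.

A meridian from $u(s)$ to $\eta$ exists by hypothesis, and it meets $\sigma$ only at $u(s)$.
Let $w$ be its midpoint. For $s'\in[0,\pi]$ there is an embedded arc of length
$\pi/2+|s-s'|<3\pi/2$ from $w$ to $u(s')$. Lemma \ref{tree}(ii) gives
\begin{equation}\label{perp}
\angle(w,u(s))=\pi/2,\qquad \angle(w,u(s'))>\pi/2\quad\text{for } s'\ne s.
\end{equation}
Let $\beta$ be the restriction of $b_w$ to $\Pi$. By (\ref{perp}), $\beta$ is nonincreasing
in the direction $e_s$, and it tends to $+\infty$ at both ends of each line
$\R\times\{y\}$. Hence
$$\psi(y)=\min_{t\in\R}\beta(t,y)$$
is well defined, convex and nonincreasing.

We claim that the slope of $\psi$ tends to $0$. If not, there is $c>0$ with
$\psi(y)\le\psi(0)-cy$ for all $y$. The closed convex set
$\{(t,y):\beta(t,y)+cy\le\psi(0)\}$ is then unbounded, so it contains a ray, in some
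direction $e_{s'}$. Proposition \ref{basic}(iv) gives $\cos\angle(w,u(s'))\ge c\sin s'$,
which is impossible by (\ref{perp}). This proves the claim.

We can therefore choose $R_k\to\infty$, with $R_k\le k$, such that
$$\psi(k-R_k)-\psi(k+R_k)\to 0.$$
Take a minimum point of $\beta$ on $\R\times\{k-R_k\}$, and let $J_k$ be the segment that
runs from this point, in the direction $e_s$, to $\R\times\{k+R_k\}$. Then
$\beta\le\psi(k-R_k)$ on $J_k$, while $\beta\ge\psi(k+R_k)$ on the whole strip
$|y-k|\le R_k$.

Let $(t_k,k)$ be the midpoint of $J_k$, and choose $m_k\in\Z$ with $0\le t_k-m_kl\le l$.
Pass to a further subsequence such that $t_k-m_kl\to t_\infty$ and $f_ka^{-m_k}w\to w'$. Up
to an additive constant, the Busemann function of $f_ka^{-m_k}w$ takes the value
$\beta(t+m_kl,k+y)$ at $f_k(t,k+y)$. In the limit, $b_{w'}\circ\phi$ is constant on the line
$(t_\infty,0)+\R e_s$, and this constant is its minimum over $\R^2$. So $w'$ is within angle
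$\pi/2$ of both endpoints of the image of this line, which gives property (1) of Lemma
\ref{key}. The restriction of $b_{w'}$ to $L'$ attains its minimum at $\phi(t_\infty,0)$,
which is property (2). This is the desired contradiction.
\end{proof}

Theorem \ref{branching} follows from Propositions \ref{two} and \ref{one}.

\section{Groups Acting on Spaces without 3-Flats}\label{noflat}

Let $X$ have cocompact isometry group and no $3$-flat, and let $H$ be a finitely generated
group with a nonelementary action on $X$. We use the notation $\nu$, $A$, $\theta$, $M$ of
Sections \ref{walks} and \ref{free}.

\begin{Prop}\label{convex}
Suppose that $H$ does not contain $F_2$. Then:

\noindent\emph{(i)} any two points of $A$ are joined in $A$ by a Tits geodesic of length at
most $\pi$;

\noindent\emph{(ii)} every point of $\p X$ is antipodal to $\nu$-almost every point of $A$.
\end{Prop}

\begin{proof}
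Let $p,q\in A$ be antipodal points that are not joined by a line; by Proposition \ref{baire}
such pairs are dense in $A\times A$. By Theorem \ref{criterion} there is a meridian
$c:[0,\pi]\to\p_TX$ from $p$ to $q$, and by Lemma \ref{tree}(iii) there is only one. Theorem
\ref{criterion}, applied with $B=A$ to the pairs $(p,q)$ and $(q,p)$, now shows that
$c(r)\in A$ for $r\ne\pi/2$. Since $A$ is closed, it contains all of $c$.

(i) Given distinct $p',q'\in A$, choose pairs $(p_n,q_n)\to(p',q')$ as above, with meridians
$c_n\subset A$. Let $c'$ be the pointwise limit of the $c_n$ along a nonprincipal
ultrafilter, taken in the compact space $A$. By Proposition \ref{basic}(ii), $c'$ is
$1$-Lipschitz for the Tits metric. Its image contains an embedded arc from $p'$ to $q'$ of
length at most $\pi$, and this arc is a geodesic by Lemma \ref{tree}(ii).

(ii) It suffices to show $\theta=\pi$, since $\delta\le\pi$ everywhere. Let $p,q,c$ be as in
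the first paragraph.

Suppose $\theta=\pi/2$. By Lemma \ref{minimum}(i), each point of $M$ is within $\pi/2$ of
both $p$ and $q$, so it equals $c(\pi/2)$. Then $M$ is a single point, which is fixed by
$H$. This is excluded because the action is nonelementary.

Suppose $\pi/2<\theta<\pi$. Theorem \ref{criterion} with $B=M$ shows that $c(r)\in M$ for
$\pi-\theta<r<\pi/2$. So $M$ contains a nondegenerate Tits segment $I$. By Lemma
\ref{minimum}(i), some $\xi\in A$ is at distance $\theta$ from each point of a countable
Tits-dense subset of $I$, and hence from each point of $I$. The geodesic from $\xi$ to a
point of $I$ meets $I$ only at that point. Continuing it a little along $I$, we obtain an
embedded arc from $\xi$ to a point of $I$ whose length lies in $(\theta,\pi]$. This
contradicts Lemma \ref{tree}(ii).
\end{proof}

\begin{Th}\label{ranktwo}
Let $X$ be a $CAT(0)$ space with cocompact isometry group and no $3$-flat. If a finitely
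generated group $H$ has a nonelementary action on $X$ in which some element is hyperbolic,
then $H$ contains $F_2$.
\end{Th}

\begin{proof}
Let $a\in H$ be hyperbolic, and suppose that $H$ does not contain $F_2$. By Proposition
\ref{convex}(ii), some $\xi\in A$ is antipodal to both $a^+$ and $a^-$. Lemma \ref{piconv}
gives $a^n\xi\to a^+$ and $a^{-n}\xi\to a^-$, so $a^\pm\in A$. By Proposition
\ref{convex}(i), Theorem \ref{branching} applies to $C=A$; let $\sigma$ be the set it
provides. By Proposition \ref{convex}(ii), almost every point of $A$ is antipodal to all
points of a countable Tits-dense subset of $\sigma$, and hence to all points of $\sigma$.
This contradicts the choice of $\sigma$.
\end{proof}

\section{Subgroups of Cocompact Groups}\label{subgroups}

Let $G$ act properly and cocompactly on $X=X_1\times\cdots\times X_n$ by isometries of the
form $(g_1,\dots,g_n)$. We recall the following facts from
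\cite[II.2.8, II.6.9, II.6.10, II.7.5, II.7.8]{BH}. The finite subgroups of $G$ have bounded
order. Each element of $G$ is elliptic or hyperbolic on each factor. Virtually solvable
subgroups of $G$ are finitely generated and virtually abelian, and every ascending chain of
virtually abelian subgroups terminates.

\subsection{Fixed Points at Infinity and Torsion}

The two lemmas below need no hypothesis on the factors. The recurrence argument in the first
is well known; compare \cite{Sw} and \cite{CM}.

\begin{Le}\label{reduce}
Let $H<G$ be finitely generated, and let $1\le i\le n$. There is a flat $E\subset X_i$ such
that $H$ fixes $\p E$ pointwise and, writing $P(E)=E\times Y$, fixes no point of $\p Y$.
\end{Le}

\begin{proof}
Since $X_i$ is proper and cocompact, its flats have bounded dimension. Among the flats whose
boundary is fixed pointwise by $H$ (points are such flats), choose one, $E$, of largest
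dimension. Suppose that $H$ fixes the endpoint of a ray $\rho$ in $Y$. Then each element of
$H$ has bounded displacement on the half-space $E\times\rho$.

Fix $e\in E$. Let $x_m\in X$ have $i$-th coordinate $(e,\rho(m))$, and other coordinates
independent of $m$. Choose $f_m\in G$ so that the points $f_mx_m$ lie in a compact set. For
each $h$ in a finite generating set of $H$, the elements $f_mhf_m^{-1}$ move these points a
bounded distance, so they take only finitely many values. After passing to a subsequence,
there is $f\in G$ with $f_mhf_m^{-1}=fhf^{-1}$ for all $m$ and all these $h$, and the
half-spaces $f_m(E\times\rho)$ converge to a flat $E'\subset X_i$ with $\dim E'=\dim E+1$.
Each $fhf^{-1}$ has bounded displacement on $E'$. So $H$ fixes the boundary of $f^{-1}E'$
pointwise, contrary to the choice of $E$.
\end{proof}

The next lemma is Theorem 1.1 of \cite{HIJKW}. For completeness we derive it from the
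results above.

\begin{Le}\label{torsion}
Every torsion subgroup of $G$ is finite.
\end{Le}

\begin{proof}
As finite subgroups have bounded order, it suffices to consider a finitely generated torsion
subgroup $N$. There is $k\ge 1$ with $h^k=1$ for all $h\in N$. Apply Lemma \ref{reduce},
regarding $X$ as a single factor, to obtain $E\times Y$.

Suppose that the action of $N$ on $Y$ is nonelementary. By Lemma \ref{hitting} there are
pairwise antipodal points $p,q,q'\in\p Y$ and elements $h_m\in N$ with $h_my\to p$ and
$h_m^{-1}y\to q$ for $y\in Y$. Lemma \ref{piconv} and induction on $j$ give $h_m^jq'\to p$
for every $j\ge 1$. For $j=k$ this says $q'=p$, which is false.

So $N$ leaves a flat in $Y$ invariant, and hence also a flat in $X$. It acts properly on
this flat, so by Bieberbach's theorem it is virtually abelian modulo a finite subgroup. Such
a finitely generated torsion group is finite.
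\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{product}}

Assume that each $X_i$ is $\pi$-visible or contains no $3$-flat, and let $H<G$ be a subgroup
that does not contain $F_2$. We must show that $H$ is finitely generated and virtually
abelian. The group $G$ is countable, and ascending chains of virtually abelian subgroups
terminate. So we may assume that $H$ is finitely generated.

We claim that for each $i$, either $H$ leaves a flat in $X_i$ invariant, or every element of
$H$ is elliptic on $X_i$. Take $E\times Y\subset X_i$ as in Lemma \ref{reduce}. If $H$
leaves a flat in $Y$ invariant, its product with $E$ is an invariant flat in $X_i$.
Otherwise the action on $Y$ is nonelementary, and Theorem \ref{pivisi} shows that $Y$ is not
$\pi$-visible. By the remark in Section \ref{parallel}, $X_i$ is not $\pi$-visible either,
so it contains no $3$-flat. If $E$ contained a line, any two antipodal points of $\p Y$
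would be joined by two meridians, one through each endpoint of that line. By Lemma
\ref{tree}(iii) and the same remark they would be joined by a line in $Y$, so $Y$ would be
$\pi$-visible. Hence $E$ is a point and $Y=X_i$. By Theorem \ref{ranktwo}, no element of $H$
is hyperbolic on $X_i$. This proves the claim.

Choose an $H$-invariant flat in each factor that has one, and let $F$ be the product of
these flats (a point if there are none). Let $N$ be the kernel of the action of $H$ on $F$.
Each element of $N$ is elliptic on every factor, so it fixes a point of $X$ and has finite
order. By Lemma \ref{torsion}, $N$ is finite.

The quotient $H/N$ is a finitely generated group of Euclidean isometries, hence linear, and
it does not contain $F_2$. By the theorem of J.~Tits (\cite{T}) it is virtually solvable.
The centralizer of $N$ in $H$ has finite index and is a central extension of a subgroup of
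$H/N$. So $H$ is virtually solvable, and therefore virtually abelian. This proves Theorem
\ref{product}, and with it Theorem \ref{main}. \qed

\end{document}
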